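\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}

\theoremstyle{definition}
\newtheorem{ques}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Or}{\mathsf{O}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[]{A discrete $p$-adic surface group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give explicit $10\times 10$ matrices which realize closed hyperbolic surface groups as discrete linear groups over every nonarchimedean local field. The same construction embeds every finitely generated virtually special group in $\SL_n(\F_p[t])$ and in the cocompact $p$-adic lattice $\SO_n(\Z[1/p])$, for some $n$ and all $p$.
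\end{abstract}

\maketitle

Closed hyperbolic surface groups are among the most familiar discrete subgroups of $\SL_n(\R)$. Over the nonarchimedean local fields, their very existence as discrete groups has been in question \cite{BFMV, FLSS}.

\begin{ques}\label{q}
Is a closed hyperbolic surface group isomorphic to a discrete subgroup of $\SL_n(k)$, for some $n$ and some nonarchimedean local field $k$?
\end{ques}

This is the linear form of a question of Fisher, Larsen, Spatzier and Stover \cite[Question 1]{FLSS}, who ask for a free action on a locally compact Euclidean building. Brody, Fisher, Mj and van Limbeek \cite[\S3.1]{BFMV} record the existence of discrete irreducible surface subgroups in products of $p$-adic groups as a folklore problem, and show that the Greenberg--Shalom hypothesis excludes them when there are at least two factors. For a single factor, irreducible means Zariski dense, and rank one is impossible because a group acting freely on a tree is free. In higher rank, the closest result we know is that of Douba, Kubrak and Tsouvkas \cite{DKT}, who find $\Z^2*\Z$ in the lattices of $\SL_3(k)$. In characteristic $p$ it would be enough to embed a surface group in $\SL_n(\F_p[t])$, but the embeddings of \cite{Button, FLSS} use two independent transcendentals. We answer Question~\ref{q} affirmatively for every $k$, and we settle the single-factor case of the folklore problem.

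A related example appears in Brody's note \cite{Brody}. Long and Reid had specialized a one-parameter family of representations, due to Magnus, to obtain a cocompact Fuchsian group in $\PSL_2(\Z[1/6])$. Brody uses the fact that such a group acts properly at the finite places exactly when it contains finitely many integer matrices, and finds an element of infinite order in which all denominators cancel. We use the same test, but for a family in which denominators cannot cancel. The leading coefficients of our generators are the transition matrices of the standard automaton recognizing reduced words in a right-angled Coxeter group (compare \cite{BH}). The resulting formula has the shape of a $W$-graph representation \cite{KL}, and following a leading coefficient modulo a prime is the classical way to prove that a group of rotations is free \cite{Sw}.

Fix a finite simplicial graph with vertex set $S$, and write $\lk(s)$ for the set of neighbors of $s$. The associated right-angled Coxeter group is
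\[ W=\langle S\mid s^2=1,\ rs=sr \text{ for } r\in\lk(s)\rangle, \]
and $\ell$ denotes its word length. A \emph{clique} is a set of pairwise adjacent vertices, possibly empty. For a vertex $s$ and a clique $\sigma$, define the clique
\[ s*\sigma=\{s\}\cup(\sigma\cap\lk(s)). \]
Let $V$ be the free $\Z[t]$-module with one basis vector $e_\sigma$ for each clique, and set
\begin{equation}\label{eq:rep}
\rho(s)e_\sigma=\begin{cases} -e_\sigma & \text{if } s\in\sigma,\\ e_\sigma+t\,e_{s*\sigma} & \text{if } s\notin\sigma.\end{cases}
\end{equation}
Thus $\rho(s)=D_s+tP_s$, where $D_s$ is diagonal with entries $\pm1$, and $P_s$ sends $e_\sigma$ to $0$ if $s\in\sigma$ and to $e_{s*\sigma}$ otherwise.

We have $P_s^2=0$, $D_sP_s=-P_s$ and $P_sD_s=P_s$, so $\rho(s)^2=1$. If $r$ and $s$ are adjacent, then $r\in s*\sigma$ if and only if $r\in\sigma$. Hence $D_r$ commutes with $P_s$, and
\begin{equation}\label{eq:edge}
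P_rP_se_\sigma=\begin{cases} 0 & \text{if } \sigma\cap\{r,s\}\neq\emptyset,\\ e_{\{r,s\}\cup(\sigma\cap\lk(r)\cap\lk(s))} & \text{otherwise.}\end{cases}
\end{equation}
This is symmetric in $r$ and $s$, so $\rho$ is a representation of $W$. The nonempty cliques span a subrepresentation, which we call $\rho^0$.

Throughout, $k$ is a nonarchimedean local field with ring of integers $\cO_k$, and $\|x\|$ is the largest absolute value of an entry of a matrix $x$. For $\lambda\in k$, we write $\rho_\lambda$ and $\rho^0_\lambda$ for the specializations at $t=\lambda$.

\begin{thm}\label{thm:norm}
If $|\lambda|>1$, then $\|\rho_\lambda(w)\|=|\lambda|^{\ell(w)}$ for every $w\in W$. In particular, $\rho_\lambda$ is faithful and has discrete image. The same holds for $\rho^0_\lambda$ if the graph is not complete.
\end{thm}

\begin{proof}
Call a sequence $s_1,\dots,s_m$ of vertices \emph{reduced} if there are no $j<i$ with $s_j=s_i$ and $s_{j+1},\dots,s_{i-1}\in\lk(s_j)$. A shortest word $w=s_1\cdots s_m$ is reduced, since otherwise two letters could be brought together and cancelled. The matrix $\lambda^{-m}\rho_\lambda(w)$ has entries in $\cO_k$, and is congruent to $P_{s_1}\cdots P_{s_m}$ modulo the maximal ideal. So it suffices to show that this product has an entry equal to $1$.

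The letters $s_j$ with $s_{j+1},\dots,s_m\in\lk(s_j)$ form a clique $\tau$. Let $\sigma_{m+1}$ be any clique disjoint from $\tau$, and put $\sigma_j=s_j*\sigma_{j+1}$ for $j=m,\dots,1$. We claim that
\begin{equation}\label{eq:alive}
s_j\notin\sigma_{j+1}\qquad(1\le j\le m).
\end{equation}
Suppose that $s=s_j$ lies in $\sigma_{j+1}$. Whenever $s\in\sigma_i$ with $i\le m$, either $s=s_i$, or else $s_i\in\lk(s)$ and $s\in\sigma_{i+1}$. Apply this for $i=j+1,\dots,m$ in turn. The first alternative never occurs, because the sequence is reduced. Therefore $s\in\tau\cap\sigma_{m+1}$, a contradiction.

By \eqref{eq:alive}, we have $P_{s_1}\cdots P_{s_m}e_{\sigma_{m+1}}=e_{\sigma_1}$. For $\rho$ we take $\sigma_{m+1}=\emptyset$. If the graph is not complete then $\tau\neq S$, and for $\rho^0$ we take $\sigma_{m+1}$ to be a single vertex outside $\tau$. This proves the formula. It follows that only the identity of $W$ maps into the open subgroup of matrices invertible over $\cO_k$, so the representation is faithful and discrete.
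\end{proof}

Now let $p$ be a prime and put $\lambda=-1/p\in\Q_p$. Theorem~\ref{thm:norm} says that the rational matrix $\rho_\lambda(w)$ has denominator exactly $p^{\ell(w)}$. This specialization also preserves a positive definite form. To see this, define a second basis $u_\kappa$, again indexed by cliques, by the unitriangular equations $e_\sigma=\sum_{\kappa\subseteq\sigma}u_\kappa$. Consider the operator which, for each clique $\kappa\subseteq\lk(s)$, negates $u_\kappa+u_{\kappa\cup\{s\}}$ and sends $u_\kappa$ to $u_\kappa+\lambda(u_\kappa+u_{\kappa\cup\{s\}})$, and which fixes the remaining basis vectors. Summing over $\kappa\subseteq\sigma$ recovers \eqref{eq:rep}, so this operator is $\rho_\lambda(s)$. On each pair $u_\kappa,u_{\kappa\cup\{s\}}$ its matrix is
\begin{equation}\label{eq:block}
\frac1p\begin{pmatrix} p-1 & 1-2p\\ -1 & 1-p\end{pmatrix},
\end{equation}
which preserves $x^2+(2p-1)y^2$. Hence $\rho_\lambda$ preserves the positive definite form $B$ for which the $u_\kappa$ are orthogonal and $B(u_\kappa,u_\kappa)=(2p-1)^{|\kappa|}$. In the original basis,
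\[ B(e_\sigma,e_\tau)=(2p)^{|\sigma\cap\tau|}. \]

To obtain surface groups, take the graph to be the $5$-cycle with vertices $0,1,2,3,4$. Then $W$ is the reflection group of a right-angled hyperbolic pentagon, and has Euler characteristic $-1/4$. There are ten nonempty cliques. In the ordered basis $e_0,e_2,e_3,e_{23},e_{01},e_1,e_{12},e_{40},e_4,e_{34}$, the representation $\rho^0$ sends the generator $0$ to
\[
\begin{pmatrix} -1&t&t&t\\ 0&1&0&0\\ 0&0&1&0\\ 0&0&0&1\end{pmatrix}\oplus
\begin{pmatrix} -1&t&t\\ 0&1&0\\ 0&0&1\end{pmatrix}\oplus
\begin{pmatrix} -1&t&t\\ 0&1&0\\ 0&0&1\end{pmatrix}\in\GL_{10}(\Z[t]),
\]
and the other four generators are obtained by rotating the indices. Each has determinant $-1$ and trace $4$.

Map $W$ onto $(\Z/2)^3$ by sending the five generators to the basis vectors $\varepsilon_1,\varepsilon_2,\varepsilon_1,\varepsilon_2,\varepsilon_3$. This map is injective on the stabilizers of the corners of the pentagon, so its kernel $\Gamma_2$ is torsion-free. The kernel has index $8$ and consists of words of even length, so it is the closed orientable surface group of genus $2$. For each $g\geq2$, fix a subgroup $\Gamma_g\le\Gamma_2$ of index $g-1$. This is the surface group of genus $g$, and $\rho^0(\Gamma_g)\le\SL_{10}(\Z[t])$.

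Let $\SO_B$ be the special orthogonal group of $B$ restricted to the span of the ten nonempty cliques. It is an absolutely almost simple $\Q$-group of type $D_5$. If $\mathbf G$ is a semisimple $\Q$-group with $\mathbf G(\R)$ compact, then $\mathbf G(\Z[1/p])$ is a cocompact lattice in $\mathbf G(\Q_p)$ \cite[\S5.4]{PR}. This applies to $\SO_B$, and to the group $\SO_n$ of the sum of $n\ge3$ squares.

\begin{thm}\label{thm:surface}
Let $g\ge2$ and let $p$ be a prime.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $\Gamma_g$ embeds in $\SL_{10}(\F_p[t])$.
\item For every $k$ and every $n\ge10$, there is a nonempty open subset of $\Hom(\Gamma_g,\SL_n(k))$ consisting of discrete faithful representations. Each of them gives a free action on the Bruhat--Tits building whose orbit maps are quasi-isometric embeddings.
\item The representation $\rho^0_{-1/p}$ embeds $\Gamma_g$ as a Zariski dense subgroup of the cocompact lattice $\SO_B(\Z[1/p])$ in $\SO_B(\Q_p)$.
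\end{enumerate}
\end{thm}

\begin{proof}
For (a), apply Theorem~\ref{thm:norm} with $k=\F_p((1/t))$ and $\lambda=t$.

For (b), fix $\lambda\in k$ with $|\lambda|>1$. Let $\theta$ be the sum of $\rho^0_\lambda$ and a trivial representation of dimension $n-10$, and extend each $P_s$ by zero. Choose representatives $X\ni1$ for the cosets $\Gamma_g\backslash W$, and let $\overline w\in X$ represent $\Gamma_gw$. Given $\psi\in\Hom(\Gamma_g,\SL_n(k))$, put
\[ T(x,s)=\theta(x)^{-1}\,\psi\big(xs\,\overline{xs}^{\,-1}\big)\,\theta(\overline{xs})\qquad(x\in X,\ s\in S). \]
The finitely many inequalities $\|T(x,s)-\lambda P_s\|<|\lambda|$ define an open set of representations. It contains the restriction of $\theta$, for which $T(x,s)=\theta(s)$.

Let $\psi$ lie in this set, and let $s_1\cdots s_m$ be a shortest word for $\gamma\in\Gamma_g$. With $x_j=\overline{s_1\cdots s_j}$ we have $x_0=x_m=1$, and so
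\[ \psi(\gamma)=T(x_0,s_1)\cdots T(x_{m-1},s_m). \]
Thus $\lambda^{-m}\psi(\gamma)$ is integral and congruent to $P_{s_1}\cdots P_{s_m}$, and the proof of Theorem~\ref{thm:norm} gives $\|\psi(\gamma)\|=|\lambda|^{\ell(\gamma)}$. Hence $\psi$ is discrete and faithful. Point stabilizers in the building are compact and $\Gamma_g$ is torsion-free, so the action is free. By the Cartan decomposition, an element $h\in\SL_n(k)$ moves the standard vertex a distance comparable to $\log\|h\|$, which gives the last assertion.

For (c), put $\lambda=-1/p$. Only Zariski density remains to be proved. Let $\mathbf H\le\SO_B$ be the identity component of the Zariski closure of $\rho^0_\lambda(W)$. Since $\Gamma_g$ has finite index in $W$, it suffices to show that $\mathbf H=\SO_B$.

We first show that $\mathbf H$ is irreducible on $\C^{10}$. Its preimage $W_1$ has finite index in $W$. Let $A$ be the $\Q_p$-algebra spanned by $\rho^0_\lambda(W_1)$, and let $\bar A$ be the image of $A\cap M_{10}(\Z_p)$ in $M_{10}(\F_p)$. Every idempotent of the form $E=P_{s_1}\cdots P_{s_m}$ lies in $\bar A$. Indeed, $w=s_1\cdots s_m$ has a positive power $w^j\in W_1$, and $\lambda^{-mj}\rho^0_\lambda(w^j)$ reduces to $E^j=E$.

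For a nonempty clique $\tau$, let $\phi_\tau$ be the functional which takes the value $1$ on $e_\kappa$ if $\kappa\cap\tau=\emptyset$, and $0$ otherwise. Let $E(\sigma,\tau)$ be the operator $v\mapsto\phi_\tau(v)e_\sigma$. Then
\begin{equation}\label{eq:mult}
E(\sigma,\tau)E(\sigma',\tau')=E(\sigma,\tau')\qquad\text{if }\tau\cap\sigma'=\emptyset.
\end{equation}
If $f=\{r,s\}$ is an edge, then $E(f,f)=P_rP_s$ by \eqref{eq:edge}. If instead $s$ is the vertex opposite the edge $f$, then $P_se_f=e_s$ and $\phi_f\circ P_s=\phi_s$, so $E(s,s)=P_sE(f,f)P_s$. Thus every $E(\sigma,\sigma)$ is a product of matrices $P_s$. For disjoint $\sigma$ and $\tau$, the product $E(\sigma,\sigma)E(\tau,\tau)=E(\sigma,\tau)$ is idempotent, and so lies in $\bar A$.

Join two nonempty cliques when they are disjoint. The resulting graph is connected and contains a triangle, so any two cliques are joined by a walk of odd length. By \eqref{eq:mult}, the algebra $\bar A$ therefore contains every $E(\sigma,\tau)$. The functional $\mathbf 1=\sum_s\phi_s-\sum_f\phi_f$, summed over the five vertices and five edges, takes the value $1$ on every basis vector. The dual basis is given by
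\[ e_{rs}^*=\mathbf 1-\phi_r-\phi_s+\phi_{rs},\qquad e_s^*=\mathbf 1-\phi_s-\sum_{f\ni s}e_f^*, \]
so the $\phi_\tau$ span the dual space and $\bar A=M_{10}(\F_p)$. Hence $A=M_{10}(\Q_p)$. The rational matrices $\rho^0_\lambda(W_1)$ then also span $M_{10}(\C)$, as required.

An irreducible connected subgroup of $\SO_{10}(\C)$ is semisimple. If its Lie algebra were not simple, then $\C^{10}$ would be a tensor product of self-dual irreducible representations of dimensions $2$ and $5$. Such a product is symplectic, and so is not orthogonal. By the Weyl dimension formula, the simple Lie algebras with an irreducible representation of dimension $10$ have type $A_1,A_2,A_3,A_4,A_9,B_2,C_5$ or $D_5$. These representations are symplectic for $A_1$ and $C_5$, and are not self-dual for $A_2,A_3,A_4$ and $A_9$.

It remains to exclude $B_2$, that is, $\mathbf H=\SO_5$ acting on $\Lambda^2\C^5$. All automorphisms of this group are inner, so by Schur's lemma each $\rho^0_\lambda(s)$ would equal $\pm\Lambda^2h$ for some $h\in\SO_5(\C)$ with $h^2=1$. But $\tr h\in\{5,1,-3\}$, so
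\[ \tr\Lambda^2h=\tfrac12\big((\tr h)^2-5\big)\in\{10,-2,2\}, \]
whereas $\rho^0_\lambda(s)$ has trace $4$. Therefore $\mathbf H=\SO_B$.
\end{proof}

Many other groups have a finite-index subgroup which embeds in some $W$. This is true of right-angled Artin groups on finite graphs \cite{DJ}, and hence of finitely generated virtually special groups \cite{HW08}. The latter include finitely generated Coxeter groups \cite{HW10}, as well as closed hyperbolic $3$-manifold groups and all hyperbolic groups acting properly and cocompactly on CAT(0) cube complexes \cite{Agol}.

\begin{thm}\label{thm:special}
Suppose that a finite-index subgroup of $G$ embeds in a finitely generated right-angled Coxeter group. Then there is an $n$ such that, for every prime $p$, the group $G$ embeds in both $\SL_n(\F_p[t])$ and $\SO_n(\Z[1/p])$. In particular, $G$ is isomorphic to a discrete subgroup of $\SL_n(k)$ for every $k$.
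\end{thm}

\begin{proof}
Let $W$ be the Coxeter group, and let $N$ be its number of cliques. By Theorem~\ref{thm:norm}, $W$ embeds in $\GL_N(\F_p[t])$, and $\rho_{-1/p}$ is faithful.

By the four-square theorem there is a quaternion with integer coordinates and norm $2p-1$. Multiplication by it is a matrix $Y\in M_4(\Z)$ with $Y^{T}Y=(2p-1)I$. Write $\rho_{-1/p}$ in the basis $u_\kappa$, replace each entry by the corresponding scalar $4\times4$ block, and conjugate by the block diagonal matrix with blocks $Y^{|\kappa|}$. Each copy of \eqref{eq:block} becomes
\[ \frac1p\begin{pmatrix} (p-1)I & -Y^{T}\\ -Y & (1-p)I\end{pmatrix}, \]
which is a symmetric involution and hence orthogonal. So $W$ embeds in $\Or_{4N}(\Z[1/p])$.

Restrict these two representations to the given subgroup of $G$, of index $d$ say, and induce to $G$. Induction preserves faithfulness, the coefficient ring and orthogonality. Appending the inverse of the determinant as a further diagonal entry, and padding with the identity, gives both embeddings with $n=4Nd+1$.

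Finally, $\SL_n(\F_p[t])$ is discrete in $\SL_n(\F_p((1/t)))$. The group $\SO_n(\Z[1/p])$ is discrete in $\SL_n(\Q_p)$, because it contains only finitely many integer matrices. Every $k$ is a finite extension of one of these fields.
\end{proof}

The vertex groups need not have order two. The \emph{graph product} of groups $G_s$, $s\in S$, is the quotient of their free product in which $G_r$ and $G_s$ commute whenever $r$ and $s$ are adjacent. Berlai and de la Nuez Gonz\'alez \cite{BN} show that graph products of linear groups over a domain are linear once indeterminates are adjoined. We can keep the local field fixed and preserve discreteness. The space used below is a finite-dimensional truncation of the graph product Fock space of \cite{CF}.

\begin{thm}\label{thm:graph}
A graph product of finitely many discrete subgroups of $\GL_b(k)$ is isomorphic to a discrete subgroup of $\GL_n(k)$ for some $n$.
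\end{thm}

\begin{proof}
By discreteness there is a $c\in k$ with $|c|\,\|g-I\|>1$ for every nontrivial $g$ in every $G_s$. The affine action $x\mapsto gx+c(g-I)$ on $M_b(k)$ embeds $G_s$ in $\GL_d(k)$, where $d=b^2+1$. Using this embedding, we may assume that $\|g\|>1$ for all $g\neq1$ in $G_s$.

Let $K/k$ be the unramified extension of degree $d^2$. Choose elements $\omega_{ij}\in\cO_K$, $1\le i,j\le d$, which reduce to a basis of the residue field extension, and define a functional on $M_d(K)$ by
\[ \phi(x)=\Big(\sum_i\omega_{ii}\Big)^{-1}\sum_{i,j}\omega_{ij}x_{ij}. \]
Then $\phi(I)=1$, and $|\phi(x)|=\|x\|$ for all $x\in M_d(k)$. The module $L=M_d(\cO_K)$ splits as $\cO_KI\oplus L'$, where $L'=L\cap\ker\phi$.

For a clique $\kappa$, let $L_\kappa\subseteq L^{\otimes S}$ be the tensor product with $L'$ in the positions belonging to $\kappa$ and $\cO_KI$ elsewhere. Put $M=\bigoplus_\kappa L_\kappa$, and let $M_s$ be the sum of those $L_\kappa$ with $\kappa\subseteq\{s\}\cup\lk(s)$. Let $G_s$ act on $K\otimes M_s$ by left multiplication in position $s$, and trivially on the other summands of $K\otimes M$.

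Suppose that $r$ and $s$ are adjacent, and group the summands according to the clique $\mu=\kappa\setminus\{r,s\}$. The sum of each group is a tensor product, whose factor in position $r$ is $L$ if $\mu\subseteq\lk(r)$ and $\cO_KI$ otherwise, and likewise for $s$. On its $K$-span, each of $G_r$ and $G_s$ acts either in its own position or trivially. So the two actions commute, and the graph product acts on $K\otimes M$.

For $g\neq1$ in $G_s$, choose $a_g\in k$ with $|a_g|=\|g\|$, and let $\bar g$ be the reduction of the matrix $g/a_g$. Then $\phi(\bar g)\neq0$. The operator $a_g^{-1}g$ preserves $M$; let $Q_g$ be its reduction. Since $|a_g|>1$, the map $Q_g$ first projects onto the reduction of $M_s$, by applying $x\mapsto\phi(x)I$ in each position outside $\{s\}\cup\lk(s)$, and then multiplies by $\bar g$ in position $s$.

For a clique $\sigma$, say that a vector in the reduction of $M$ has \emph{type} $\sigma$ if it is a pure tensor $\bigotimes_rx_r$ with $\phi(x_r)\neq0$ for all $r$, and with $x_r$ scalar for $r\notin\sigma$. Such a vector is nonzero. If $s\notin\sigma$, then $Q_g$ takes vectors of type $\sigma$ to vectors of type $s*\sigma$.

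Write a nontrivial element of the graph product as $g_1\cdots g_m$, with $1\ne g_j\in G_{s_j}$ and $m$ minimal. The sequence $s_1,\dots,s_m$ is reduced, since otherwise two factors could be merged. By \eqref{eq:alive}, with $\sigma_{m+1}=\emptyset$, we have $Q_{g_1}\cdots Q_{g_m}(I^{\otimes S})\neq0$. As $|a_{g_1}\cdots a_{g_m}|>1$, the element $g_1\cdots g_m$ does not preserve $M$. The stabilizer of $M$ is open, so the representation is faithful and discrete. Restricting scalars from $K$ to $k$ completes the proof.
\end{proof}

The least $n$ for which $\SL_n(k)$ contains a discrete closed hyperbolic surface group thus lies between $3$ and $10$; we have not determined it. Our examples need higher rank, and they do not decide whether a surface group embeds in $\PGL_2$ of a global function field, which is also asked in \cite{FLSS}.

\end{document}
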